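\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,bm,mathrsfs}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pd}{\mathbb{P}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tm}{\mathscr{T}}
\newcommand{\Jm}{\mathscr{J}}
\newcommand{\xv}{\mathbf{x}}
\newcommand{\yv}{\mathbf{y}}
\newcommand{\zv}{\mathbf{z}}
\newcommand{\uv}{\mathbf{u}}
\newcommand{\xiv}{\bm{\xi}}
\newcommand{\Xiv}{\bm{\Xi}}
\newcommand{\YY}{\langle\mathbf{Y}\rangle}
\newcommand{\mf}{\mathfrak{m}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\begin{document}

\title[Products and polynomial shifts]{The Manin--Peyre conjecture\\
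for torsors defined by products and polynomial shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{rational points, Manin--Peyre conjecture, Cox rings, Gowers norms,
polynomial progressions}

\begin{abstract}
We prove the Manin--Peyre conjecture for every smooth split projective variety
over $\Q$ whose Cox ring has relations $x_{i1}\cdots x_{iJ_i}=F_i(\yv)$, where
the $F_i$ are pairwise nonproportional polynomials with nonzero linear part.
The number of relations, their degrees, the dimension and the Picard rank are
all arbitrary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Manin's conjecture}

Let $X$ be a smooth projective variety over $\Q$ with big anticanonical class
and a Zariski dense set of rational points. Let $H$ be the height attached to
an adelic metric on $\omega_X^{-1}$, and write $N_{U,H}(B)$ for the number of
rational points of height at most $B$ on an open subset $U$. The conjectures of
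Manin \cite{FMT} and Peyre \cite{Pe1,Pe2} predict that
\begin{equation}\label{MC}
  N_{U,H}(B)=(c_{X,H}+o(1))B(\log B)^{\rk\Pic X-1}
\end{equation}
for a suitable dense $U$ and an explicit constant $c_{X,H}$. In general a thin
set has to be discarded as well, but this will not be necessary for the
varieties considered here.

Most known cases carry a group action with a dense orbit, as in
\cite{FMT,BT,CLT} and the recent preprint \cite{Hom}, or have so many variables
that the circle method applies, as in \cite{Bir,PS}. A third route, opened by
Salberger \cite{Sal}, is to count integral points on a universal torsor. Its
success depends on the relations in the Cox ring of $X$. Blomer, Br\"udern,
Derenthal and Gagliardi \cite{BBDG} set up a general framework for a single
relation. Subject to conditions that are checked by linear programming, they
obtain \eqref{MC} when this relation is
\begin{equation}\label{single}
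  x_{11}x_{12}+x_{21}x_{22}+z_1^{h_1}\cdots z_b^{h_b}=0 .
\end{equation}
Here we treat a class of Cox rings with arbitrarily many relations.

\subsection{Torsors with many equations}

Let $\yv=(y_1,\dots,y_m)$, let $J_1,\dots,J_k\ge2$, and consider the affine
variety $V$ given by
\begin{equation}\label{torsor}
  M_i=F_i(\yv),\qquad M_i=x_{i1}x_{i2}\cdots x_{iJ_i}\qquad(1\le i\le k).
\end{equation}
We call $X$ \emph{split} if it is geometrically integral and $\Pic X$ is free
of finite rank and equal to the geometric Picard group.

\begin{theorem}\label{main}
Let $X$ be a smooth split projective variety over $\Q$ with Cox ring
\[
  \Q[\xv,\yv]/(M_1-F_1,\dots,M_k-F_k),
\]
the variables and relations being homogeneous. Suppose that
$F_1,\dots,F_k\in\Q[\yv]$ are pairwise nonproportional and that each has a
nonzero linear part. Then there is a dense open subset $U\subseteq X$ such that
\eqref{MC} holds with Peyre's constant, for every adelic metric on
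$\omega_X^{-1}$. Moreover, the points of $U(\Q)$ of height at most $B$ become
equidistributed in $X(\Ad_\Q)$ with respect to the Tamagawa measure.
\end{theorem}

Nothing is assumed about the nonlinear parts of the $F_i$. For example, with
$F_i=t-P_i(\zv)$ the theorem covers the relations
\begin{equation}\label{chain}
  M_1+P_1(\zv)=M_2+P_2(\zv)=\dots=M_k+P_k(\zv)
\end{equation}
for any distinct polynomials $P_i$. Up to a sign, \eqref{single} is an instance
with $k=2$.

\subsection{Blow-ups over toric varieties}

Such Cox rings have a simple geometric source. Let $Y$ be a smooth split
projective toric variety. By a \emph{toric translate} we mean the image of a
torus-invariant prime divisor under an automorphism of $Y$ defined over $\Q$.
Given toric translates $D_1,\dots,D_h$, put $X_0=Y\times\Pd^1$. Let $X_j$ be
the blow-up of $X_{j-1}$ along the copy of $D_j$ in the strict transform of
$Y\times\{0\}$ or of $Y\times\{\infty\}$.

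\begin{theorem}\label{blowup}
The conclusions of Theorem~\ref{main} hold for $X_h$.
\end{theorem}

If $Y=\Pd(\mathscr O\oplus\mathscr O(d))$ over $\Pd^b$, then the section
$t+uP(\zv)=0$ is a toric translate for \emph{every} form $P$ of degree $d$. Any
$h$ distinct forms $P_j$ therefore give a variety of dimension $b+2$ and Picard
rank $h+3$. When only finitely many projective transformations preserve all the
hypersurfaces $P_i=P_j$, the identity component of the automorphism group of
$X_h$ acts trivially on $\Pd^b$. It then has no dense orbit.

\subsection{The affine problem}

We call the system \eqref{torsor} \emph{triangular} if the $F_i$ are distinct
and
\begin{equation}\label{triangular}
  F_i=y_{\nu(i)}+P_i(y_1,\dots,y_{\nu(i)-1}),\qquad P_i\in\Z[\yv],
\end{equation}
for certain indices $\nu(i)$, which may coincide. Let $J=m+J_1+\dots+J_k$ and
$\xiv=(\xv,\yv)=(\xi_1,\dots,\xi_J)$. A vector
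$\Xiv=(\mathbf X,\mathbf Y)\in\R_{>0}^J$ is \emph{balanced} if, for each $i$,
all monomials occurring in $M_i-F_i$ take the same value $N_i=Y_{\nu(i)}$ at
$\Xiv$. We put $\YY=Y_1\cdots Y_m$. The Leray form on $V$ is
\begin{equation}\label{leray}
  \omega=\pm\,\mathrm d\yv\wedge\bigwedge_{i=1}^k
  \frac{\mathrm dx_{i2}\wedge\dots\wedge\mathrm dx_{iJ_i}}{x_{i2}\cdots x_{iJ_i}} .
\end{equation}

\begin{theorem}\label{boxes}
For every triangular system there is $c>0$ with the following property. Fix
$A\ge1$ and a function $w(\xiv)=\prod_l w_l(\xi_l)$ with
$w_l\in C_c^\infty(\R)$. Suppose that $\Xiv$ is balanced and that
\begin{equation}\label{range}
  \exp\big(\sqrt{\log B}\big)\le\Xi_l\le B\qquad(1\le l\le J).
\end{equation}
Let $1\le q_0\le(\log B)^A$ and $\mathbf c\in\Z^J$. Then
\[
  \sum_{\substack{\xiv\in V(\Z),\ \xi_1\cdots\xi_J\ne0\\ \xiv\equiv\mathbf c\bmod q_0}}
  w(\xiv/\Xiv)
  =\Big(\sigma_\infty\prod_p\sigma_p+O\big(\exp(-(\log B)^c)\big)\Big)\YY ,
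\]
where $\sigma_\infty=\int_{V(\R)}w\,|\omega|$ and $\sigma_p$ is the
$|\omega|_p$-measure of $\{\xiv\in V(\Z_p):\xiv\equiv\mathbf c\bmod q_0\}$.
\end{theorem}

Suppose for instance that in \eqref{chain} the $M_i$ and $P_i$ are forms of
degree $d$, and that $\zv$ has $b\ge1$ entries. We then obtain the
Hardy--Littlewood formula for $R=k-1$ forms of degree $d$ in $dR+d+b$
variables. Square-root cancellation in the circle method would require more
than $2dR$ variables.

\subsection{The methods}

The sum in Theorem~\ref{boxes} is a correlation
$\sum_{\yv}\prod_if_i(F_i(\yv))$, where $f_i(n)$ counts factorizations of $n$
into factors of prescribed sizes. For linear $F_i$, correlations of the divisor
function and of norm form representation functions were evaluated by Matthiesen
\cite{Mat} and by Browning and Matthiesen \cite{BM}, using the method of Green
and Tao \cite{GT1}. Gowers uniformity of higher divisor functions is proved in
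\cite{MSTT}. For the primes, asymptotic formulae along polynomial progressions
were found by Tao and Ziegler \cite{TZ2} and by Matthiesen, Ter\"av\"ainen and
Wang \cite{MTW}. Our problem differs from these in two ways. The sizes of the
factors are localized, and some variables are smaller than every power of the
others.

The proof has two main steps. In Section~\ref{sec:pet} we bound a polynomial
correlation over an arbitrarily lopsided balanced box by a single Gowers norm,
with polynomial losses. This uses the PET induction of Bergelson and Leibman
\cite{BL}, arranged as in \cite{TZ1}, and the concatenation theorem of Kravitz,
Kuca and Leng \cite{KKL}. The scheme goes back to Peluse and Prendiville, see
\cite{Pel}. The additional input is Lemma~\ref{weyl}, which needs no lower
bound on the sides of the box.

In Section~\ref{sec:gowers} we show that $f_i$ is close in Gowers norm to its
major arc model. Here we use the inverse theorem of Leng, Sah and Sawhney
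\cite{LSS} and Leng's equidistribution theorem \cite{Leng}, and we treat
bilinear sums as in \cite{GT3}. The $f_i$ are unbounded, but no pseudorandom
majorant is needed. Instead we iterate the ``stashing'' device of Manners
\cite{Man}; a similar iteration occurs in \cite{AS}.

To pass from boxes to points of bounded height, we separate the boxes with a
short side, as in \cite{BB,BBDG}. For these an upper bound that loses a factor
$(\log B)^\varepsilon$ is enough, and we obtain one from Hooley's
$\Delta$-functions.

\medskip\noindent\emph{Notation.}
We write $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\Z$. The
divisor function is $\tau$, with $\tau(-n)=\tau(n)$ and $\tau(0)=0$. Quotients
of vectors are taken componentwise, and $\E$ denotes an average. The letter $c$
stands for a small positive constant that may change from line to line, and
$C_0$ for a fixed large one. Implied constants may depend on all data that are
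declared fixed, including the system \eqref{torsor}.

\part{Heights and measures on the torsor}

\section{The torsor in Cox coordinates}\label{sec:torsor}

In this section $X$ is as in Theorem~\ref{main} and $r=\rk\Pic X$. We put the
equations into triangular form and reduce the theorem to a counting problem on
$V$ (Proposition~\ref{unfold}).

\subsection{A normal form}

The projection $V\to\Ad^m$ is surjective with fibres of dimension $J-m-k$.
Hence $V$ is a complete intersection, and no variable is constant on it. The
degrees of the variables are therefore nonzero. They generate the effective
cone $\Eff X$, which contains no line. Fix an integral linear form $a_0$ on
$\Pic X$ that is positive on all of them.

\begin{lemma}\label{normal}
After a homogeneous linear change of variables, the system \eqref{torsor} is
triangular. The class $\kappa=\sum_{\rho}\deg y_\rho$ lies in the interior of
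$\Eff X$.
\end{lemma}

\begin{proof}
Number the $y_\rho$ so that $a_0(\deg y_\rho)$ is nondecreasing. For each class
$d$, make a generic linear substitution among the $y_\rho$ of degree $d$. The
last of them then occurs in the linear part of every $F_i$ of degree $d$. A
nonlinear monomial of $F_i$ contains only variables with a smaller value of
$a_0$. After rescaling $x_{i1}$ we thus have \eqref{triangular} with rational
coefficients. To clear denominators, take $\nu=1,2,\dots$ in turn, and rescale
$y_\nu$ and the $x_{i1}$ with $\nu(i)=\nu$ by a common factor. The $F_i$ remain
nonproportional, so they are distinct.

Let $a\in(\Eff X)^\vee$ satisfy $a(\kappa)=0$. Then $a(\deg y_\rho)=0$ for all
$\rho$, so $a(\deg M_i)=0$ and hence $a(\deg x_{ij})=0$. Thus $a=0$, which
proves the second claim.
\end{proof}

For a triangular system, let $V^\circ\subseteq V$ be the open set where all
coordinates are nonzero and where $F_i\ne F_j$ whenever $i\neq j$ and
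$\nu(i)=\nu(j)$.

\subsection{Heights and Tamagawa measures}

Let $T$ be the split torus with character group $\Pic X$. The common zero set
$W\subset V$ of the elements of a very ample degree has codimension at least
two. Its complement $\Tm=V\setminus W$ is a universal torsor
$\pi\colon\Tm\to X$ under $T$; see \cite[\S1.6]{ADHL}. The set $V^\circ$ is
$T$-invariant and does not meet $W$, since $W$ is cut out by monomials. We put
$U=\pi(V^\circ)$.

As $V$ is rational, $X$ is stably rational, and its Brauer group is that of
$\Q$. Peyre's constant is therefore
\[
  c_{X,H}=\alpha(X)\,\mu_\infty(X(\R))\prod_p\Big(1-\frac1p\Big)^r\mu_p(X(\Q_p)),
  \qquad
  \alpha(X)=\frac1{(r-1)!}\int_{(\Eff X)^\vee}e^{-a(-K_X)}\,\mathrm da,
\]
where $\mu_v$ is the local Tamagawa measure and $\mathrm da$ is normalized by
the lattice dual to $\Pic X$.

The form $\omega$ is regular and nowhere zero on the smooth variety $\Tm$, and
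$T$ acts on it through $\kappa$. Divide it by the invariant form
$\bigwedge_j\mathrm dt_j/t_j$ along the fibres of $\pi$. For each $\xiv\in\Tm$
this gives a nonzero element $\omega_{\xiv}$ of the fibre of $\omega_X$ at
$\pi(\xiv)$, with $\omega_{t\xiv}=\kappa(t)\omega_{\xiv}$. In particular
$-K_X=\kappa$. Put $h_v(\xiv)=\|\omega_{\xiv}\|_v$. By the definitions of $H$
and $\mu_v$ (compare \cite{Sal}), we have $H(\pi(\xiv))=\prod_vh_v(\xiv)$ for
$\xiv\in\Tm(\Q)$, and
\begin{equation}\label{fubini}
  \int_{\Tm(\Q_v)}\phi\,\frac{|\omega|_v}{h_v}
  =\int_{X(\Q_v)}\int_{T(\Q_v)}\phi(t\xiv)\prod_{j=1}^r\frac{\mathrm dt_j}{|t_j|_v}\,\mathrm d\mu_v
\end{equation}
for every continuous $\phi$ of compact support.

Let $\mathscr W$ be the closure of $W$ in $\Ad^J_\Z$, and let $\Tm(\Z_p)$ be
the set of $\xiv\in V(\Z_p)$ whose reduction does not lie on $\mathscr W$. By
spreading out, there is a finite set $S_0$ of primes such that for
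$p\notin S_0$ we have $h_p=1$ on $\Tm(\Z_p)$, and every fibre of
$\Tm(\Z_p)\to X(\Q_p)$ is one orbit of $T(\Z_p)$.

\subsection{The counting problem}

A nonnegative function $\phi=\prod_v\phi_v$ is called \emph{admissible} if, for
some finite set $S\supseteq S_0$,
\begin{itemize}
\item $\phi_\infty$ is continuous with compact support in $\Tm(\R)$;
\item for $p\in S$, $\phi_p$ is locally constant with compact support in
  $\Tm(\Q_p)\cap\Z_p^J$;
\item for $p\notin S$, $\phi_p$ is the indicator function of $\Tm(\Z_p)$.
\end{itemize}
For $a\in(\Pic X)_\R^\vee$, the vector $\Xiv(a)=(e^{a(\deg\xi_l)})_l$ is
balanced and has $\YY=e^{a(\kappa)}$. Define
\[
  \mathscr N_\phi(B)=\int_{a(\kappa)\le\log B}\ \sum_{\xiv\in V^\circ(\Q)}
  \phi_\infty\big(\xiv/\Xiv(a)\big)\prod_p\phi_p(\xiv)\,\mathrm da .
\]

\begin{prop}\label{unfold}
Theorem~\ref{main} holds for $X$ provided that every admissible $\phi$
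satisfies
\begin{equation}\label{goal}
  \mathscr N_\phi(B)=\Big(\alpha(X)\prod_v\int\phi_v\,|\omega|_v+o(1)\Big)B(\log B)^{r-1}.
\end{equation}
\end{prop}

\begin{proof}
Let $g=\prod_vg_v\ge0$ be a function on $X(\Ad_\Q)$ with $g_\infty$ continuous,
$g_p$ locally constant, and $g_p=1$ for almost all $p$. Linear combinations of
such functions are uniformly dense, so it suffices to count with the weight
$g$.

Using local sections of $\pi$ and a partition of unity, choose $\phi_v\ge0$ of
compact support and invariant under the maximal compact subgroup of $T(\Q_v)$,
such that
\[
  \int\phi_\infty(\xiv/\Xiv(a))\,\mathrm da=g_\infty(\pi(\xiv)),\qquad
  \sum_{t\in T(\Q_p)/T(\Z_p)}\phi_p(t\xiv)=g_p(\pi(\xiv)).
\]
For almost all $p$ the indicator function of $\Tm(\Z_p)$ will do. For the
others we move the support into $\Z_p^J$ by means of the cocharacter $a_0$.
Then $\phi$ is admissible. Since
$T(\Q)/\{\pm1\}^r=\bigoplus_pT(\Q_p)/T(\Z_p)$, we have
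\[
  \sum_{\substack{P\in U(\Q)\\H(P)\le B}}g(P)
  =2^{-r}\int\sum_{\substack{\xiv\in V^\circ(\Q)\\H(\pi(\xiv))\le B}}
  \phi_\infty\big(\xiv/\Xiv(a)\big)\prod_p\phi_p(\xiv)\,\mathrm da .
\]
Here
$H(\pi(\xiv))=e^{a(\kappa)}h_\infty(\xiv/\Xiv(a))\prod_ph_p(\xiv)$.

Split $\phi$ into finitely many admissible functions $\phi'$, on the support of
each of which $\prod_vh_v$ lies in an interval $[h',(1+\varepsilon)h']$. The
contribution of $\phi'$ to the last integral lies between
$\mathscr N_{\phi'}(B/((1+\varepsilon)h'))$ and $\mathscr N_{\phi'}(B/h')$.
Apply \eqref{goal} and let $\varepsilon\to0$. The weighted count, divided by
$B(\log B)^{r-1}$, then tends to
\[
  2^{-r}\alpha(X)\prod_v\int\phi_v\frac{|\omega|_v}{h_v}
  =\alpha(X)\int g_\infty\,\mathrm d\mu_\infty\prod_p\Big(1-\frac1p\Big)^r\int g_p\,\mathrm d\mu_p ,
\]
where we used \eqref{fubini}.
\end{proof}

\part{The asymptotic formula}

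Throughout this part the system \eqref{torsor} is triangular and $B$ is large.
We put
\[
  L=\log B,\qquad Z=\exp(\sqrt L),
\]
and write $f\lesssim g$ for $f\ll L^{O(1)}g$. Unless something else is said,
the hypotheses of Theorem~\ref{boxes} are in force. Thus $q_0\lesssim1$.

We shall use two elementary facts repeatedly. First, $F_i$ is monic and linear
in $y_{\nu(i)}$, and $F_i\ll Y_{\nu(i)}$ in the box $|y_\rho|\le C_0Y_\rho$. So
every fixed moment of $\tau(F_i(\yv))$ over this box is $\lesssim1$. By
H\"older's inequality, every set $\mathscr E$ of integer points in the box
satisfies
\begin{equation}\label{holder}
  \sum_{\yv\in\mathscr E}\prod_i\tau(F_i(\yv))^{O(1)}
  \lesssim\YY\big(\#\mathscr E/\YY\big)^{1/2}.
\end{equation}
Second, let $g$ be supported in a fixed cube of $\R^b$, with total variation
$\lesssim1$ on every line parallel to an axis. For $q\le Z\le\min Z_\rho$,
comparing sum and integral one variable at a time gives
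\begin{equation}\label{riemann}
  \sum_{\zv\equiv\zv_0\bmod q}g\Big(\frac{z_1}{Z_1},\dots,\frac{z_b}{Z_b}\Big)
  =\frac{Z_1\cdots Z_b}{q^b}\Big(\int g+O\Big(\frac{L^{O(1)}q}{Z}\Big)\Big).
\end{equation}

\section{Local analysis}\label{sec:local}

\subsection{A model for one monomial}\label{sec:model}

Fix $i$ and omit it from the notation. Thus $M=x_1\cdots x_d$ with $d\ge2$, and
$N=X_1\cdots X_d$. We write $w_j$ and $\mathbf c$ for the weights and residues
belonging to these variables. Put $f(0)=0$ and
\[
  f(n)=\sum_{\substack{M(\xv)=n\\ \xv\equiv\mathbf c\bmod q_0}}\prod_{j=1}^dw_j(x_j/X_j)
  \qquad(n\ne0).
\]
The real density of $M$ is
\[
  I(t)=\int w_1\Big(\frac t{u_2\cdots u_d}\Big)w_2(u_2)\cdots w_d(u_d)
  \frac{\mathrm du_2\cdots\mathrm du_d}{|u_2\cdots u_d|}.
\]
It has bounded support. Since $|t|\ll|u_j|\ll1$ in the integral, we have
\begin{equation}\label{Ibound}
  |I(t)|+|tI'(t)|\ll(1+|\log|t||)^{d-1}.
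\end{equation}
Hence $I_*(t)=I(t)1_{|t|\ge1/N}$ has total variation $\lesssim1$. Its
arithmetic counterparts are
\[
  S(a/q)=\int_{\substack{\xv\in\widehat\Z^d\\ \xv\equiv\mathbf c\bmod q_0}}
  e\Big(\frac{aM(\xv)}q\Big)\mathrm d\xv,\qquad
  \psi(q;n)=\sum_{\substack{a\bmod q\\(a,q)=1}}S(a/q)\,e\Big(-\frac{an}q\Big).
\]
For a parameter $1\le R\le Z^{1/10}$, our model for $f$ is
\[
  f^\sharp(n)=I_*(n/N)\sum_{q\le R}\psi(q;n).
\]

\begin{lemma}\label{typeI}
We have $f(n),f^\sharp(n)\lesssim\tau(n)^{d+1}$. Moreover,
\begin{equation}\label{convolution}
  f^\sharp(n)=I_*(n/N)\sum_{\substack{n=ab\\1\le a\le R}}\lambda_a(b),
\end{equation}
where $\lambda_a$ has period $q_0$ and $\lambda_a(b)\lesssim\tau(a)^{d+1}$.
\end{lemma}

\begin{proof}
We have $\psi(q;n)=\prod_p\psi_p(p^{v_p(q)};n)$, where $S_p$ and $\psi_p$ are
defined with $\Z_p$ in place of $\widehat\Z$. Let $\beta=v_p(q_0)$ and
$p\nmid a$. The integral over $x_1$ in $S_p(a/p^e)$ vanishes unless
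$v_p(x_2\cdots x_d)\ge e-\beta$. Hence
$|S_p(a/p^e)|\le(e+1)^dp^{\beta-e}$.

Substituting $ux_1$ for $x_1$, with a unit $u\equiv1\bmod q_0$, shows that
$S_p(a/p^e)$ depends only on $a\bmod p^\beta$. If $\beta=0$, then $\psi_p$ is
therefore a multiple of a Ramanujan sum. If $\beta\ge1$, then $\psi_p(p^e;n)$
vanishes unless $v_p(n)\ge e-\beta$. In both cases
\begin{equation}\label{psibound}
  |\psi_p(p^e;n)|\le p^{2\beta}(e+1)^d\,(p^e,n)\,p^{-e}.
\end{equation}
Thus $|\psi(q;n)|\le q_0^2\tau(q)^d(q,n)/q$. Summing over $q$ gives the bound
for $f^\sharp$, and the bound for $f$ is clear.

The same substitution gives $\psi(q;un)=\psi(q;n)$. So for $g\mid q$ and
$(b,q/g)=1$ we may write $\psi(q;gb)=\theta_{q,g}(b)$, where $\theta_{q,g}$ has
period $q_0$ and is bounded by $q_0^2\tau(q)^dg/q$. Removing the coprimality
condition by M\"obius inversion yields \eqref{convolution} with
\[
  \lambda_a(b)=\sum_{\substack{q\le R\\a\mid q}}\ \sum_{gg'=a}\mu(g')\theta_{q,g}(g'b).
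  \qedhere
\]
\end{proof}

\begin{lemma}\label{progressions}
For every arithmetic progression $\mathscr P$ one has
$\sum_{n\in\mathscr P}(f(n)-f^\sharp(n))\lesssim NR^{-1/2}$.
\end{lemma}

\begin{proof}
If the common difference exceeds $R$, this follows from Cauchy's inequality and
Lemma~\ref{typeI}. Otherwise we detect the congruence by additive characters.
Let $q\le R$ and $(a,q)=1$, and let $\Jm$ be an interval. It is enough to show
that
\[
  \sum_{n/N\in\Jm}g(n)e(an/q)=N\,S(a/q)\int_{\Jm}I(t)\,\mathrm dt+O\big(L^{O(1)}NR^4/Z\big)
\]
for $g=f$ and for $g=f^\sharp$. For $f$, sort $\xv$ into classes modulo $qq_0$
and use \eqref{riemann}. For $f^\sharp$, insert the definition of $\psi$. The
fraction $a/q$ gives the main term. There are at most $R^2$ other fractions,
and each contributes $\lesssim R^2$ by partial summation.
\end{proof}

\subsection{The singular series}

We restore the index $i$. For $\mathbf q=(q_1,\dots,q_k)$ put
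\[
  \mathscr A(\mathbf q)=\int_{\substack{\yv\in\widehat\Z^m\\ \yv\equiv\mathbf c\bmod q_0}}
  \prod_{i=1}^k\psi_i(q_i;F_i(\yv))\,\mathrm d\yv .
\]

\begin{lemma}\label{series}
We have $\sum_{\mathbf q}|\mathscr A(\mathbf q)|(\max_iq_i)^c\ll q_0^{O(1)}$
and $\sum_{\mathbf q}\mathscr A(\mathbf q)=\prod_p\sigma_p$. For $p\nmid q_0$
we have $\sigma_p=1+O(p^{-1-c})$.
\end{lemma}

\begin{proof}
The integral is a product of local factors $\mathscr A_p(e_1,\dots,e_k)$, where
$e_i=v_p(q_i)$. Let $e=\max_ie_i$ and $\beta=v_p(q_0)$. We claim that
\begin{equation}\label{Ap}
  \mathscr A_p(e_1,\dots,e_k)\ll p^{O(\beta)}(e+1)^{O(1)}p^{-e(1+c)}.
\end{equation}
For $e\le\beta$ this follows from \eqref{psibound}, so let $e>\beta$.

Suppose that $e_i=e$ for exactly one $i$. Shifting $y_{\nu(i)}$ by multiples of
$p^{e-1}$ changes only the $i$-th factor of the integrand, and averages it to
zero. Hence $\mathscr A_p=0$.

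Now suppose that $e_i=e_j=e$ with $i\ne j$. The polynomials $F_i,F_j$ are
irreducible and nonproportional, so substituting $y_{\nu(i)}=-P_i$ in $F_j$
gives a nonzero polynomial. A fixed nonzero polynomial is divisible by $p^v$ on
a set of measure $O(p^{-cv})$, uniformly in $p$. For $u\ge v$, the set where
$p^u\mid F_i$ and $p^v\mid F_j$ therefore has measure $O(p^{-u-cv})$. The same
holds with $i$ and $j$ exchanged, and so
\[
  \int_{\Z_p^m}(p^e,F_i)(p^e,F_j)\,\mathrm d\yv\ll(e+1)^2p^{e(1-c)}.
\]
Together with \eqref{psibound} this proves \eqref{Ap}. The first assertion
follows by taking the Euler product.

Let $\varrho_{i,p}$ be the density of the image under $M_i$ of Haar measure on
the given residue class in $\Z_p^{J_i}$. Then
\begin{equation}\label{rho}
  \varrho_{i,p}(n)\le(1+v_p(n))^{J_i-1}.
\end{equation}
The sum $\sum_{e\le E}\psi_{i,p}(p^e;n)$ is the mean of $\varrho_{i,p}$ over
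$n+p^E\Z_p$. As $E\to\infty$ it converges to $\varrho_{i,p}$ in $L^k(\Z_p)$.
Each $F_i$ is uniformly distributed in $\Z_p$, so the Euler factor at $p$
equals $\int_{\yv\equiv\mathbf c}\prod_i\varrho_{i,p}(F_i(\yv))\,\mathrm d\yv$.
By \eqref{leray} this is $\sigma_p$.
\end{proof}

\section{Polynomial progressions in lopsided boxes}\label{sec:pet}

\subsection{Box norms}

Let $f$ be a function on $\Z/N'\Z$, and let $\mf_1,\dots,\mf_s$ be probability
measures on this group. The associated box norm is given by
\[
  \|f\|_{\mf_1,\dots,\mf_s}^{2^s}
  =\E_n\,\E_{h_j^0,h_j^1\sim\mf_j}\prod_{\epsilon\in\{0,1\}^s}
  \mathcal C^{|\epsilon|}f(n+h_1^{\epsilon_1}+\dots+h_s^{\epsilon_s}),
\]
where $\mathcal C$ is complex conjugation. When all $\mf_j$ are uniform, this
is the Gowers norm $\|f\|_{U^s}$. We write
$\partial_af(n)=f(n)\overline{f(n+a)}$.

If $\sum_n\mf_j(n)^2\le K/N'$ for all $j$, then $h_j^1-h_j^0$ takes no value
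with probability more than $K/N'$. In that case
\begin{equation}\label{boxtogowers}
  \|f\|_{\mf_1,\dots,\mf_s}^{2^s}
  \le K^s\,\E_{a_1,\dots,a_s}\big|\E_n\partial_{a_1}\cdots\partial_{a_s}f(n)\big|
  \le K^s\|f\|_{U^{s+1}}^{2^s}.
\end{equation}

We need the concatenation theorem of \cite[Section~6]{KKL} in the following
form; see also \cite{GS}.

\begin{lemma}\label{concat}
Let $s\ge1$, and let $\ell$ be a power of $2$. There is $t\ge\ell$ with the
following property. For each $u$ in a finite set, let
$\mf_{1,u},\dots,\mf_{s,u}$ be uniform measures on symmetric multisets in
$\Z/N'\Z$. Suppose that $|f|\le1$ and
$\E_u\|f\|_{\mf_{1,u},\dots,\mf_{s,u}}\ge\delta$. Then the box norm of $f$ with
respect to all the measures
\[
  \mf_{j,u_{i_1}}*\dots*\mf_{j,u_{i_\ell}}\qquad(1\le j\le s,\ 1\le i_1<\dots<i_\ell\le t)
\]
has mean $\gg\delta^{O(1)}$ over $u_1,\dots,u_t$. The constants depend only on
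$s$ and $\ell$.
\end{lemma}

\subsection{Small values of polynomials modulo one}

In the next two lemmas $P\in\Z[\uv]$ is a fixed nonzero polynomial. The vector
$\uv$ is uniformly distributed over the integer points with
$|u_\rho|\le U_\rho$, where $U_\rho\ge1$. We suppose that every monomial of $P$
takes a value at least $M$ at $\mathbf U$.

\begin{lemma}\label{weyl}
There is a constant $C$ with the following property. Let $0<\eta\le1/2$,
$0<\theta\le\eta^C$ and $\alpha\in\R$. Suppose that, with probability at least
$\eta$, one has $P(\uv)\ne0$ and $\|\alpha P(\uv)\|\le\theta$. Then
$\|q\alpha\|\le\eta^{-C}\theta/M$ for some integer $1\le q\le\eta^{-C}$.
\end{lemma}

\begin{proof}
Let $C'$ be large in terms of $P$. Fix the variables with
$U_\rho\le\eta^{-C'}$ so that the conditional probability is still at least
$\eta$. The resulting polynomial is nonzero, and its coefficients are at most
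$\eta^{-O(1)}$ in modulus. Let $b\uv^{\mathbf e}$ be one of its terms of
maximal total degree $D$. Then $\mathbf U^{\mathbf e}\ge\eta^{O(1)}M$.

Apply Cauchy's inequality $e_\rho$ times in the direction of $u_\rho$, for each
$\rho$. This shows that our event contains a parallelepiped with edges
$h_1,\dots,h_D$ in these directions for a proportion $\gg\eta^{2^D}$ of all
choices of the $h_l$. Here $|h_l|\le2U_\rho$ when $h_l$ has direction $\rho$.
The alternating sum over the vertices gives
\[
  \|\alpha b\,\mathbf e!\,h_1\cdots h_D\|\le2^D\theta .
\]

We now use Vinogradov's lemma \cite[Lemma~3.2]{GT2}. Suppose that
$\|\beta h\|\le\theta'$ for a proportion $\eta'$ of the integers $|h|\le H$,
and that $\theta'$ and $1/H$ are less than a suitable power of $\eta'/2$. The
lemma then gives $\|q\beta\|\ll\eta'^{-O(1)}\theta'/H$ for some
$1\le q\ll\eta'^{-O(1)}$. Apply this to $h_1,\dots,h_D$ in turn, each time
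fixing $q$ by the pigeonhole principle. We obtain
$\|qb\,\mathbf e!\,\alpha\|\le\eta^{-O(1)}\theta/\mathbf U^{\mathbf e}$ with
$1\le q\le\eta^{-O(1)}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{spread}
Let $\mf_{\uv}$ be the uniform measure on $\{P(\uv)h:|h|\le H\}\subset\Z$. If
$\ell$ is large in terms of $P$, and $\uv_1,\dots,\uv_\ell$ are independent
copies of $\uv$, then
\[
  \E\,1_{P(\uv_1)\cdots P(\uv_\ell)\ne0}\sum_n(\mf_{\uv_1}*\dots*\mf_{\uv_\ell})(n)^2
  \ll_\ell\frac1{MH}+H^{-c\ell},
\]
where $c$ depends only on $P$.
\end{lemma}

\begin{proof}
By Parseval's identity the left side is $\int_0^1G(\alpha)^\ell\,\mathrm d\alpha$,
where $G(\alpha)=\E\,1_{P(\uv)\ne0}|\widehat\mf_{\uv}(\alpha)|^2$. Suppose that
$G(\alpha)\ge2\eta$. Then, with probability at least $\eta$, we have
$P(\uv)\neq0$ and $\|\alpha P(\uv)\|\le\eta^{-1/2}/H$. For
$\eta\ge H^{-1/(C+1)}$, Lemma~\ref{weyl} confines $\alpha$ to a set of measure
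$O(\eta^{-2C-1}/(MH))$. It remains to sum over dyadic values of $\eta$.
\end{proof}

\subsection{A generalized von Neumann theorem}

\begin{prop}\label{neumann}
Fix distinct polynomials $P_1,\dots,P_k\in\Z[z_1,\dots,z_b]$. There are $s$ and
$c>0$ with the following property. Let $Z_1,\dots,Z_b,N\ge Z$, and suppose that
every monomial of every $P_i$ takes the value $N$ at $(Z_1,\dots,Z_b)$. Let
$N'\asymp N$, and let $f_1,\dots,f_k$ be functions on $\Z/N'\Z$ bounded by $1$.
Then
\[
  \E_{|z_\rho|\le C_0Z_\rho}\Big\|\prod_{i=1}^kf_i(\,\cdot+P_i(\zv))\Big\|_{U^2}
  \ll\|f_1\|_{U^s}^c+Z^{-c}.
\]
\end{prop}

\begin{proof}
We may assume that $k\ge2$. It suffices to prove the same bound for
\begin{equation}\label{plain}
  \Big|\E_{\zv}\E_n\prod_if_i(n+P_i(\zv))\Big|.
\end{equation}
Indeed, we may then apply it to the functions $\partial_a\partial_{a'}f_i$,
average over $a,a'$, and use H\"older's inequality; this increases $s$ by $2$.
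So suppose that \eqref{plain} is at least $\delta$, where $\delta$ is small and
$\delta\ge Z^{-c}$. We must show that $\|f_1\|_{U^s}\ge\delta^{O(1)}$.

\smallskip\emph{Step 1: Restriction to lines.}
Let $d$ be the largest degree of the $P_i$. Call $z_\rho$ \emph{long} if
$Z_\rho\ge N^{1/d}$. Every monomial of every $P_i$ contains a long variable.
Put
\[
  K=N^{1/(2d)},\qquad\varepsilon=\delta^{C_1},\qquad H=\varepsilon K,
\]
where $C_1$ is a large constant. If $c$ is small, then $H\ge N^{1/(4d)}$.

Let $v_\rho$ run over the integers with $|v_\rho|\le\varepsilon Z_\rho/K$ if
$z_\rho$ is long, and put $v_\rho=0$ otherwise. Replace $\zv$ by
$\zv+t\mathbf v$, and average over $\mathbf v$ and over $|t|\le K$. This
changes \eqref{plain} by $O(\varepsilon)$. No difference of two of the
polynomials $P_i(\zv+t\mathbf v)$ is constant in $t$. Assign the sizes
$Z_\rho$, $Z_\rho/K$ and $K$ to $z_\rho$, $v_\rho$ and $t$. Then all monomials
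of these polynomials have size $N$.

\smallskip\emph{Step 2: Linearization.}
By a \emph{family} we mean finitely many polynomials $Q_\alpha\in\Z[\uv,t]$,
with a marked index $\alpha_0$, such that all monomials have size $N$ and no
difference $Q_\alpha-Q_\beta$ with $\alpha\neq\beta$ is constant in $t$. The
family is \emph{large} if
\[
  \E_{\uv}\Big|\E_{n,t}\prod_\alpha f_{\alpha,\uv}(n+Q_\alpha(\uv,t))\Big|\ge\delta^{O(1)}
\]
for some functions $f_{\alpha,\uv}$ bounded by $1$ with
$f_{\alpha_0,\uv}=f_1$. Step~1 provides a large family with
$\uv=(\zv,\mathbf v)$. Subtracting one member from all members preserves
largeness. In this step, degrees and leading terms refer to $t$.

Let $D$ be the largest degree of a difference, and suppose that $D\ge2$. Then
$\deg(Q_{\alpha_0}-Q_\beta)=D$ for some $\beta$, and we normalize so that
$Q_\beta=0$. Shift $t$ by a new variable $|h|\le H$, at the cost of
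$O(\varepsilon)$, and apply Cauchy's inequality in $n$ and $t$. This removes
the function with index $\beta$ and leaves the polynomials
\[
  Q_\alpha(\uv,t+h),\quad Q_\alpha(\uv,t+h')\qquad(\alpha\ne\beta).
\]
We append $h,h'$ to $\uv$, assign them the size $K$, and mark
$Q_{\alpha_0}(\uv,t+h)$. Putting $h=h'$ shows that copies of different
$Q_\alpha$ have nonconstant difference. The two copies of one $Q_\alpha$ have
constant difference only if $Q_\alpha$ is linear, and we then merge the two
functions into one. This does not affect the marked member. We have obtained a
new large family.

The process can be made to reach $D=1$. Let $w_j$ be the number of distinct
leading coefficients among the $Q_\alpha$ of degree $j$. If all $Q_\alpha$ with
$\alpha\ne\beta$ have the same leading term, then the new family has a smaller
value of $D$. Otherwise choose $\gamma\ne\beta$ so that $Q_\gamma$ has least
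degree among the members whose leading term differs from that of
$Q_{\alpha_0}$. Subtract $Q_\gamma(\uv,t+h)$ from the new family. The marked
member still has degree $D$, so this is a valid normalization for the next
round. For $j>\deg Q_\gamma$ the number $w_j$ is unchanged, and for
$j=\deg Q_\gamma$ it drops by one. Thus $(w_D,\dots,w_1)$ decreases
lexicographically. The number of rounds is therefore bounded in terms of the
$P_i$, and we choose $C_1$ so large that all errors $O(\varepsilon)$ are
negligible.

When $D=1$, normalize so that $Q_{\alpha_0}=0$. Let
$c_1(\uv),\dots,c_{s'}(\uv)$ be the coefficients of $t$ in the other members.
They are nonzero polynomials, and their monomials have size $N/K$. For
$|h_j|\le H$, replace $t$ by $t+\sum_jh_j$ and $n$ by $n-\sum_jc_j(\uv)h_j$.
The argument of the $j$-th function is then independent of $h_j$. After $s'$
applications of Cauchy's inequality we obtain
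\begin{equation}\label{afterpet}
  \E_{\uv}\|f_1\|_{\mf_{1,\uv},\dots,\mf_{s',\uv}}\ge\delta^{O(1)},
\end{equation}
where $\mf_{j,\uv}$ is uniform on the multiset $\{c_j(\uv)h:|h|\le H\}$.

\smallskip\emph{Step 3: Concatenation.}
Every entry of $\uv$ has a range of length at least $Z^{1/(4d)}$. So the $\uv$
with some $c_j(\uv)=0$ form a proportion $O(Z^{-1/(4d)})$, and we discard them
from \eqref{afterpet}.

Lemma~\ref{spread} applies to each $c_j$ with $M=\varepsilon^{O(1)}N/K$. Take
for $\ell$ a large power of $2$. Since $H\ge N^{1/(4d)}$, the $\ell$-fold
convolutions of the $\mf_{j,\uv}$ have squared $\ell^2$-norm at most
$\delta^{-O(1)}/N$ on average. They are supported on integers of size $O(N)$,
so this remains true modulo $N'$.

Now apply Lemma~\ref{concat} to \eqref{afterpet}. By Markov's inequality, there
is a choice of the parameters for which the resulting box norm is at least
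$\delta^{O(1)}$ and all its measures have squared $\ell^2$-norm at most
$\delta^{-O(1)}/N$. The proof is completed by \eqref{boxtogowers}.
\end{proof}

\section{Gowers uniformity of products}\label{sec:gowers}

We return to the notation of Section~\ref{sec:model}. Both $f$ and $f^\sharp$
are supported on $\Jm=[-C_0N,C_0N]$. For a function $h$ on $\Jm$ we put
\[
  \|h\|_{U^s}^{2^s}=N^{-s-1}\sum_{n,a_1,\dots,a_s\in\Z}\partial_{a_1}\cdots\partial_{a_s}h(n).
\]
If $10C_0N\le N'\ll N$, this agrees with the norm on $\Z/N'\Z$ up to a bounded
factor. The aim of this section is the following estimate.

\begin{prop}\label{uniform}
For each $s\ge2$ there is $c>0$ such that, for any fixed $\eta>0$ and
$\exp(L^\eta)\le R\le Z^{1/10}$, one has
\[
  \|f-f^\sharp\|_{U^s}\ll\exp(-(\log R)^c).
\]
\end{prop}

\subsection{Nilsequences}

We use the terminology of \cite{Leng}. Given $0<\delta<1/2$, call a quantity
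\emph{moderate} if it is at most $\exp((\log(2/\delta))^{O(1)})$. The letter
$Q$ denotes a moderate quantity, which may change from line to line unless it
has a subscript.

A nilsequence $\varphi(\mathbf n)=F(g(\mathbf n)\Gamma)$ on $G/\Gamma$ is
\emph{moderate} if it has degree $O(1)$, dimension $(\log(2/\delta))^{O(1)}$,
and moderate complexity and Lipschitz norm. This class is closed under shifts,
complex conjugation and products of boundedly many factors. We say that $h$
\emph{correlates} with a function $\varphi$ if
$|\sum_nh(n)\varphi(n)|\ge N/Q$.

Let $\mathscr B$ be a product of at most four intervals, of lengths $N_l$, on
which $|n_l|\le QN_l$. A real polynomial
$\sum\gamma_{\mathbf e}\mathbf n^{\mathbf e}$ is \emph{slow} on $\mathscr B$ if
there is a moderate integer $q\ge1$ with
$\|q\gamma_{\mathbf e}\|\le Q\mathbf N^{-\mathbf e}$ for all $\mathbf e\ne0$.
By binomial expansion, this means that a moderate multiple of the polynomial
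has moderate smoothness norm on $\mathscr B$.

Suppose that $G$ has step $\sigma\ge1$ and that $F$ has a vertical frequency
$\chi$ of moderate size. That is, $F(gx)=e(\chi(g))F(x)$ for $g$ in the last
nontrivial term $G_{(\sigma)}$ of the lower central series. We call $\varphi$
\emph{reducible} on $\mathscr B$ if there are at most $\dim G$ horizontal
characters $\eta_l$ of moderate size with two properties. Each $\eta_l\circ g$
is slow on $\mathscr B$, and $\chi$ vanishes on $G'_{(\sigma)}$, where
$G'=\bigcap_l\ker\eta_l$. For $\chi=0$ this holds trivially.

We use the following facts about moderate nilsequences.
\begin{itemize}
\item[(N1)] If $|h|\le1$ and $\|h\|_{U^s}\ge1/Q$, then $h$ correlates with a
  moderate nilsequence \cite[Theorem~1.2]{LSS}.
\item[(N2)] Up to a uniform error $1/Q$, a moderate nilsequence is a sum of
  moderately many moderate nilsequences on the same nilmanifold, each with a
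  vertical frequency of moderate size. This is the vertical Fourier expansion
  \cite[Appendix~A]{Leng}.
\item[(N3)] Let $\varphi$ have such a vertical frequency, and suppose that
  $|\E_{\mathscr B}\varphi|\ge1/Q$. There is a moderate $Q_0$, depending only
  on $Q$ and the bounds for $\varphi$, such that $\varphi$ is reducible on
  $\mathscr B$ whenever all $N_l\ge Q_0$ \cite[Theorem~4]{Leng}.
\item[(N4)] Let $\varphi$ be reducible on $\Jm$, and let $Q$ be given. Then
  $\Jm$ splits into moderately many progressions, on each of which $\varphi$
  is within $1/Q$ of a moderate nilsequence of step at most $\sigma-1$.
\end{itemize}
Step zero means constant. Statement (N4) is the usual consequence of the
factorization lemma and the bounds for Mal'cev bases in
\cite[Appendices~A, B]{Leng}. One writes $g=\varepsilon g'\gamma$ with
$\varepsilon$ smooth, $\gamma$ rational and $g'$ valued in $G'$. One then
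passes to progressions on which $\varepsilon$ is almost constant and
$\gamma\Gamma$ is constant. Since $F$ is invariant under the central subgroup
$G'_{(\sigma)}$, the resulting nilsequence descends to $G'/G'_{(\sigma)}$.

We first extend (N1) to unbounded functions.

\begin{lemma}\label{stash}
Let $h$ be supported on $\Jm$, with $\sum_n|h(n)|^{2^s}\le N/\delta$ and
$\|h\|_{U^s}\ge\delta$. Then $h$ correlates with $1_{\mathscr P}\varphi$ for
some interval $\mathscr P$ and some moderate nilsequence $\varphi$.
\end{lemma}

\begin{proof}
Consider the Gowers inner product
\[
  N^{-s-1}\sum_{n,\mathbf a}\prod_{\epsilon\in\{0,1\}^s}
  \mathcal C^{|\epsilon|}h_\epsilon(n+\epsilon\cdot\mathbf a),
\]
where each $h_\epsilon$ is either $h$ or the restriction of a moderate
nilsequence to $\Jm$. Suppose that its modulus is at least $1/Q$. This holds
initially, when all $h_\epsilon$ equal $h$.

Choose $\epsilon\ne0$ with $h_\epsilon=h$. Up to conjugation, the inner product
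is $N^{-1}\sum_{n\in\Jm}h(n)\overline{D(n)}$, where $D$ is the dual function of
the other entries, restricted to $\Jm$. By H\"older's inequality, $\sup|D|$ is
moderate. By Cauchy's inequality, $N^{-1}\sum|D(n)|^2\ge1/Q$.

The last sum is the inner product with $h_\epsilon$ replaced by $D$. The other
entries have moderate $U^s$-norm, again by H\"older's inequality. Hence the
Gowers--Cauchy--Schwarz inequality gives $\|D\|_{U^s}\ge1/Q$. By (N1), $D$
correlates with a moderate nilsequence. In other words, we may replace
$h_\epsilon$ by the restriction of a moderate nilsequence and retain a lower
bound $1/Q$.

After $2^s-1$ such replacements only $h_0=h$ is left. Now fix $\mathbf a$ by
the pigeonhole principle.
\end{proof}

\subsection{Proof of Proposition~\ref{uniform}}

Put $h=f-f^\sharp$ and $\delta=\exp(-(\log R)^c)$, and suppose that
$\|h\|_{U^s}\ge\delta$. Fixed powers of $L$ are less than $1/\delta$. If $c$ is
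small, then all moderate quantities below are less than $R^{1/10}$.

We shall prove the following claim.
\begin{quote}
If $h$ correlates with $1_{\mathscr P}\varphi$, where $\mathscr P$ is a
progression and $\varphi$ is moderate of step $\sigma\ge1$, then the same is
true for some $\mathscr P'$ and some $\varphi'$ of smaller step.
\end{quote}
By Lemmas~\ref{typeI} and~\ref{stash}, the hypothesis of the claim holds for
some $\sigma=O(1)$. Iterating the claim gives a progression on which the sum of
$h$ has modulus at least $NR^{-1/10}$. This contradicts
Lemma~\ref{progressions}.

It remains to prove the claim. The Fourier transform of
$1_{\mathscr P\cap\Jm}$ has $L^1$-norm $O(L)$, so we may replace
$1_{\mathscr P}$ by a linear phase. We absorb this phase in $\varphi$, which
does not change the step. By (N2) we may also assume that $\varphi$ has a
vertical frequency $\chi$. By (N4) and the pigeonhole principle, it now
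suffices to show that $\varphi$ is reducible on $\Jm$.

One of $f$ and $f^\sharp$ correlates with $\varphi$. We show that this leads to
one of two situations.
\begin{itemize}
\item[(I)] There are moderate integers $a\ge1$, $a'\ge0$ and an interval
  $\Jm'$ of integers of size $O(N)$ such that
  $|\sum_{b\in\Jm'}\varphi(ab+a')|\ge N/Q$.
\item[(II)] There are intervals $\Jm_1,\Jm_2$ of lengths $N_1,N_2$, with
  $\Jm_l\subseteq[-QN_l,QN_l]$ and $N_1N_2\ge N/Q$, and coefficients
  $\alpha,\beta$ of mean square at most $1$, such that
  \[
    \big|\E_{a\in\Jm_1}\E_{b\in\Jm_2}\alpha(a)\beta(b)\varphi(ab)\big|\ge1/Q .
  \]
  Moreover $N_1,N_2\ge Q_0$, where the moderate number $Q_0$ may be prescribed
  in terms of this $Q$.
\end{itemize}
If $f$ correlates with $\varphi$, then (II) holds with $a=x_1$ and
$b=x_2\cdots x_d$, because both ranges have length at least $Z$.

If $f^\sharp$ correlates with $\varphi$, we insert \eqref{convolution}. Some
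range $A\le a<2A$ with $A\le R$, together with some class of $b$ modulo $q_0$,
contributes at least $N/Q_1$. On this class $\lambda_a(b)$ depends only on $a$.
Let $Q_2$ be $Q_1$ times a large power of $L$.

Suppose that $A\ge2Q_0Q_2$. Cut the range of $a$ into intervals of length about
$A/Q_2$. On an interval containing $a_0$, replace $I_*(ab/N)$ by $I_*(a_0b/N)$.
By \eqref{Ibound} the total error is $\lesssim N/Q_2$, which is negligible. The
variable $b$ has a range of length $\asymp N/A\ge Z$. So one of the intervals
gives (II), with a value of $Q$ independent of $Q_0$. If instead $A<2Q_0Q_2$,
we fix $a$ and remove $I_*$ by partial summation. This gives (I).

In case (I), apply (N3) to the sequence $b\mapsto g(ab+a')$. If
$\eta(g(ab+a'))$ is slow on $\Jm'$, then $\eta\circ g$ is slow on $\Jm$, as one
sees on multiplying by a power of $a$. Hence $\varphi$ is reducible on $\Jm$.

In case (II), two applications of Cauchy's inequality give
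\[
  \E_{a,a'\in\Jm_1}\E_{b,b'\in\Jm_2}
  \varphi(ab)\overline{\varphi(a'b)}\,\overline{\varphi(ab')}\varphi(a'b')\ge1/Q .
\]
The summand is a moderate nilsequence in four variables on $(G/\Gamma)^4$. It
has step $\sigma$, at most twice the degree of $\varphi$, and vertical
frequency $(\chi,-\chi,-\chi,\chi)$. We choose $Q_0$ so that (N3) applies to
it. Let $\eta_l^*$ be the resulting horizontal characters of $G^4$, and let
$\eta_l$ be their restrictions to the first factor.

For $j\ge1$, the coefficient of $a^jb^j$ in the slow polynomial belonging to
$\eta_l^*$ is the coefficient of $n^j$ in $\eta_l(g(n))$. Since
$N_1N_2\ge N/Q$, it follows that $\eta_l\circ g$ is slow on $\Jm$. Finally, let
$G'=\bigcap_l\ker\eta_l$. Then $G'\times\{1\}^3$ lies in the kernel of every
$\eta_l^*$, so $\chi$ vanishes on $G'_{(\sigma)}$. Thus $\varphi$ is again
reducible on $\Jm$. This proves the claim and the proposition. \qed

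\section{Counting in boxes}\label{sec:boxes}

We now prove Theorem~\ref{boxes}. Let $w_0(\yv)$ be the part of $w$ belonging
to $\yv$, and put
$\Phi(\yv)=w_0(\yv/\mathbf Y)1_{\yv\equiv\mathbf c\bmod q_0}$. By
\eqref{holder} we may drop the conditions $y_\rho\ne0$. The sum to be evaluated
is then
\[
  \sum_{\yv}\Phi(\yv)\prod_{i=1}^kf_i(F_i(\yv)).
\]

\subsection{Step 1: Inserting the models}

Number the equations so that $\nu(1)\ge\dots\ge\nu(k)$. Take $s$ large enough
for Proposition~\ref{neumann} to apply to each collection
$\{P_j:\nu(j)=\nu\}$, with any member in the first place. Let $c_1<1$ be an
admissible exponent in Proposition~\ref{uniform} for this $s$. Define
\[
  R_k=Z^{1/(10k)},\qquad\log R_{i-1}=(\log R_i)^{c_1/2}\qquad(1\le i\le k),
\]
and form $f_i^\sharp$ with the parameter $R_i$. Then $R_0\ge\exp(L^c)$.

We replace $f_1,f_2,\dots$ by their models, in this order. The error at the
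$i$-th stage is
\[
  E_i=\sum_{\yv}\Phi(\yv)\prod_jg_j(F_j(\yv)),
\]
where $g_j=f_j^\sharp$ for $j<i$, $g_i=f_i-f_i^\sharp$, and $g_j=f_j$ for
$j>i$. Write $R=R_{i-1}$, $\nu=\nu(i)$, $N=Y_\nu$ and
$\zv=(y_1,\dots,y_{\nu-1})$. By Proposition~\ref{uniform},
\[
  \|g_i\|_{U^s}\ll\exp(-(\log R)^2).
\]

For each $j$ with $\nu(j)\le\nu$, replace $g_j(n)$ by zero when $\tau(n)>R$.
By \eqref{holder} this changes $E_i$ by $O(\YY R^{-1/3})$. The truncated
functions are bounded by $R^{O(1)}$. All fixed moments of $\tau$ are
$\lesssim1$, and the $U^s$-norm is dominated by the $L^{2^s}$-norm. So the
truncated $g_i$ still satisfies $\|g_i\|_{U^s}\ll R^{-A'}$ for every fixed
$A'$.

Choose a prime $N'\asymp N$ that is large enough to prevent wrapping around,
and fix all variables except $y_\nu$. The factors with $\nu(j)<\nu$ are then
constant. The factors with $\nu(j)>\nu$ are models with parameter at most $R$.
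Their product with $\Phi$ is a sum of at most $R^k$ terms. Each term is a
function of total variation $\lesssim1$, multiplied by a periodic function
whose period and size are $R^{O(1)}$.

The Fourier coefficients of a progression in $\Z/N'\Z$ have $\ell^1$-norm
$O(L)$. Hence those of this product have $\ell^1$-norm $R^{O(1)}$. Every
Fourier coefficient of a function is bounded by its $U^2$-norm, so the sum over
$y_\nu$ is
\[
  \ll NR^{O(1)}\Big\|\prod_{\nu(j)=\nu}g_j(\,\cdot+P_j(\zv))\Big\|_{U^2}.
\]
Summing over the other variables and applying Proposition~\ref{neumann}, we
find that
\[
  E_i/\YY\ll R^{-1/3}+R^{O(1)}\big(R^{-cA'}+Z^{-c}\big)\ll R_0^{-1/3}.
\]
Here we took $A'$ large and used that $R=Z^{o(1)}$.

\subsection{Step 2: The main term}

It remains to evaluate $\sum_{\yv}\Phi(\yv)\prod_if_i^\sharp(F_i(\yv))$. Since
$\Xiv$ is balanced, we have $F_i(\yv)/N_i=F_i(\yv/\mathbf Y)$. Open the sums
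over $q_i\le R_i$, sort $\yv$ into classes modulo $q_0q_1\cdots q_k$, and apply
\eqref{riemann}. This gives
\[
  \YY\sum_{q_i\le R_i}\mathscr A(\mathbf q)\int w_0(\yv)\prod_iI_{i*}(F_i(\yv))\,\mathrm d\yv
  +O\big(\YY Z^{-1/2}\big).
\]
By \eqref{Ibound}, all moments of $I_i(F_i(\yv))$ over a bounded set are
finite. Replacing $I_{i*}$ by $I_i$ therefore changes the integral by
$O(Z^{-1/2})$. By \eqref{leray} it then becomes $\sigma_\infty$. By
Lemma~\ref{series}, the sum over $\mathbf q$ is $\lesssim1$ and equals
$\prod_p\sigma_p+O(R_0^{-c})$. This completes the proof of
Theorem~\ref{boxes}. \qed

\section{Upper bounds and a sieve}\label{sec:sieve}

\subsection{Boxes with a short side}

The next bound does not require \eqref{range}.

\begin{lemma}\label{upper}
Let $\Xiv$ be balanced, with $C_0^{-1}\le\Xi_l\le B$ for all $l$. For every
$\varepsilon>0$, the number of $\xiv\in V^\circ(\Q)\cap\Z^J$ with
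$|\xi_l|\le C_0\Xi_l$ is $O(\YY L^\varepsilon)$.
\end{lemma}

\begin{proof}
Hooley's function $\Delta_d(n)$ is the maximum, over real
$u_1,\dots,u_{d-1}$, of the number of tuples $(n_1,\dots,n_{d-1})$ with
$n_1\cdots n_{d-1}\mid n$ and $e^{u_j}<n_j\le e^{u_j+1}$. We put
$\Delta_d(0)=0$. For coprime $a,b$ one has
$\Delta_d(ab)\le\tau_d(a)\Delta_d(b)$. By Hall and Tenenbaum \cite{HT},
\[
  \sum_{n\le x}\Delta_d(n)\ll x(\log 2x)^\varepsilon .
\]

Fix $\nu$ and put $N=Y_\nu$. For the $k'$ indices $i$ with $\nu(i)=\nu$, let
$h_i\ll N$ be distinct integers, and let $D$ be the product of their
differences. For large $N$, Henriot's uniform version of the Nair--Tenenbaum
bound \cite[Corollary~1]{Hen} gives
\[
  \sum_{|t|\le C_0N}\prod_i\Delta_{J_i}(|t+h_i|)
  \ll\prod_{p\mid D}\Big(1+\frac1p\Big)^{O(1)}\frac N{(\log N)^{k'}}
  \prod_i\sum_{1\le n\ll N}\frac{\Delta_{J_i}(n)}n\ll NL^\varepsilon .
\]

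If $M_i=n\ne0$ in our box, then $X_{ij}|n|/N\ll|x_{ij}|\ll X_{ij}$. The number
of such factorizations is therefore
\[
  \ll\Delta_{J_i}(|n|)\big(\log(2+N/|n|)\big)^{J_i-1}.
\]
Let $A'$ be large. When all $|t+h_i|$ exceed $N(\log N)^{-A'}$, the logarithmic
factors are $O(L^\varepsilon)$. The other $t$ contribute $O(N)$, by H\"older's
inequality and the moments of $\tau$. So the equations $M_i=t+h_i$ have
$O(NL^\varepsilon)$ solutions in the box with nonzero $x_{ij}$. This is
trivially true for bounded $N$ as well.

On $V^\circ$, the values $h_i=P_i(y_1,\dots,y_{\nu-1})$ are distinct. We may
thus apply this bound for $\nu=m,m-1,\dots,1$ in turn.
\end{proof}

\subsection{Coprimality conditions}

From now on $V$ comes from a variety $X$ as in Section~\ref{sec:torsor}.

\begin{lemma}\label{codim}
There are coprime $G_1,G_2\in\Z[\yv]$ with the following property. If
$\xiv\in V(\Z_p)\setminus\Tm(\Z_p)$, then $p$ divides both $G_1(\yv)$ and
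$G_2(\yv)$, or $p^2$ divides some $F_i(\yv)$. The $|\omega|_p$-measure of
$V(\Z_p)\setminus\Tm(\Z_p)$ is $O(p^{-3/2})$.
\end{lemma}

\begin{proof}
Let $T'$ be the torus of scalings of the $x_{ij}$ that fix every $M_i$. It has
dimension $J-m-k$. It acts by graded automorphisms of the Cox ring, and so it
preserves $W$. Let $W'\subseteq W$ be the set where no $M_i$ has two vanishing
variables. The action on $W'$ is free and fixes $\yv$. Since
$\dim W\le J-k-2$, the image of $W'$ in $\Ad^m$ has codimension at least two.
It therefore lies in the common zero set of two coprime polynomials $G_1,G_2$.

For any indices $j_1,\dots,j_k$, the polynomials
$G_l\prod_i\prod_{j\ne j_i}x_{ij}$ vanish on $W$, and hence on $\mathscr W$. If
no $F_i(\yv)$ is divisible by $p^2$, we can choose the $j_i$ so that the double
product is a $p$-adic unit. This proves the first claim.

The relevant $\yv\in\Z_p^m$ thus form a set of measure $O(p^{-2})$. The second
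claim follows from \eqref{rho} and H\"older's inequality.
\end{proof}

\begin{prop}\label{sieved}
Fix an admissible function $\phi$. Uniformly for balanced $\Xiv$ satisfying
\eqref{range}, we have
\[
  \sum_{\xiv\in V^\circ(\Q)}\phi_\infty(\xiv/\Xiv)\prod_p\phi_p(\xiv)
  =\Big(\prod_v\int\phi_v\,|\omega|_v+o(1)\Big)\YY\qquad(B\to\infty).
\]
\end{prop}

\begin{proof}
Extend $\phi_\infty$ to a continuous function of compact support on $\R^J$. It
can be approximated uniformly, within a fixed cube, by linear combinations of
nonnegative product weights. By Theorem~\ref{boxes} the cube contains $O(\YY)$
of our points. So we may replace $\phi_\infty$ by one such weight $w$. For
$p\in S$, the function $\phi_p$ on $V(\Z_p)$ depends only on a residue class.
By \eqref{holder}, the conditions $F_i\ne F_j$ defining $V^\circ$ change the
sum by $o(\YY)$.

Fix a large number $P$. If the factors $\phi_p$ with $p>P$ are omitted, then
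Theorem~\ref{boxes} evaluates the sum. By Lemmas~\ref{series} and~\ref{codim},
the resulting constant tends to the asserted one as $P\to\infty$. It remains to
bound the contribution of those $\xiv$ that lie outside $\Tm(\Z_p)$ for some
$p>P$.

For $P<p\le L^A$, apply Theorem~\ref{boxes} with $q_0=p$ to each of the at most
$p^J$ classes on $\mathscr W$. By Lemmas~\ref{series} and~\ref{codim}, the
total is $\ll(P^{-1/2}+o(1))\YY$.

For $p>L^A$ we use the first part of Lemma~\ref{codim}. The $\yv$ for which
some nonzero $F_i(\yv)$ is divisible by the square of such a prime form a
proportion $O(L^{-A})$ of the box. Those for which such a prime divides both
$G_1(\yv)$ and $G_2(\yv)$ form a proportion $O(L^{1-A}+L/Z)$, by Ekedahl's
sieve for lopsided boxes \cite[Lemma~2.1]{BHB}. The power of $L$ in
\eqref{holder} does not depend on $A$. So these $\yv$ contribute $o(\YY)$ when
$A$ is large. Now let $P\to\infty$.
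\end{proof}

\section{The Manin--Peyre conjecture}

We are ready to prove Theorem~\ref{main}. By Proposition~\ref{unfold} it is
enough to verify \eqref{goal}.

The sum in the definition of $\mathscr N_\phi(B)$ runs over nonzero integers.
It is therefore empty unless $a(\deg\xi_l)\ge-O(1)$ for all $l$. Since $\kappa$
lies in the interior of $\Eff X$, these inequalities and $a(\kappa)\le L$
confine $a$ to a set of diameter $O(L)$. In particular, all entries of
$\Xiv(a)$ are at most $B'=B^{C}$ for some constant $C$. We apply the results of
Section~\ref{sec:sieve} with $B'$ in place of $B$.

By Lemma~\ref{upper}, the range $a(\kappa)\le L/2$ contributes
$\lesssim B^{1/2}$. Next fix a slice $a(\kappa)=t$ with $L/2\le t\le L$, and
consider the part of it where $a(\deg\xi_l)\le\sqrt{\log B'}$ for a given $l$.
If $\deg\xi_l$ is proportional to $\kappa$, this part is empty. Otherwise it
has $(r-1)$-dimensional volume $O(L^{r-3/2})$. By Lemma~\ref{upper}, all these
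parts together contribute $O(BL^{r-3/2+\varepsilon})$. The same bounds hold for
their contribution to the integral of $e^{a(\kappa)}$.

For the remaining $a$, Proposition~\ref{sieved} applies. Hence
\[
  \mathscr N_\phi(B)=\Big(\prod_v\int\phi_v\,|\omega|_v+o(1)\Big)
  \int_{\substack{a\in(\Eff X)^\vee\\a(\kappa)\le L}}e^{a(\kappa)}\,\mathrm da
  +o(BL^{r-1}).
\]
The set $\{a\in(\Eff X)^\vee:a(\kappa)\le t\}$ has volume $\alpha(X)t^r/r$. So
the last integral is $(\alpha(X)+o(1))BL^{r-1}$. This proves \eqref{goal}, and
with it Theorem~\ref{main}. \qed

\part{Applications}

\section{Varieties with a torus action}

\subsection{Proof of Theorem~\ref{blowup}}

The Cox ring of $Y$ is a polynomial ring $\Q[\yv]$. An automorphism of $Y$
induces a ring automorphism that permutes the homogeneous components. This
preserves the ideal $(\yv)$, which is the sum of the components of nonzero
degree. It therefore acts invertibly on $(\yv)/(\yv)^2$. Hence the polynomial
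defining a toric translate has a nonzero linear part. Let $F_1,\dots,F_k$
define the distinct divisors among $D_1,\dots,D_h$. They are pairwise
nonproportional.

At each stage the centre is a smooth divisor in one of the two sections. So
$X_h$ is smooth, projective and split, and both sections remain isomorphic to
$Y$. The action of $\mathbb G_{\mathrm m}$ on $\Pd^1$ lifts to $X_h$. The two
sections are the only prime divisors fixed pointwise.

Suppose that the divisor $F_i=0$ occurs $J_i-1$ times among the $D_j$. Its
preimage in $X_h$ then has $J_i$ components. The action has weights $0$ and
$\pm1$ on the normal bundle of each centre, so all these components have
trivial generic isotropy. By Hausen and S\"u\ss\ \cite[Theorem~1.2]{HS}, the
Cox ring of $X_h$ is
\[
  \Q[\yv,s_0,s_\infty,\xv]/(x_{i1}\cdots x_{iJ_i}-F_i(\yv):1\le i\le k).
\]
Their result is stated over an algebraically closed field. It descends to $\Q$
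because all the divisors and sections involved are defined over $\Q$. We count
$s_0$ and $s_\infty$ among the $y$-variables and apply Theorem~\ref{main}. \qed

\subsection{Arrangement varieties}

Theorem~\ref{main} also applies to many of the general arrangement varieties of
\cite{HHW}. Their Cox rings are built from monomials $T_0,\dots,T_n$ in
disjoint sets of variables and from linear forms $\ell_0,\dots,\ell_n$ in
general position on $\Pd^b$. The relations among the $T_i$ are the linear
relations among the $\ell_i$. Suppose that the variety is smooth, projective
and split, that the $\ell_i$ are rational, and that at most $b$ of the $T_i$
fail to be squarefree.

Extend the forms belonging to these exceptional monomials to a system of
coordinates on $\Pd^b$, and adjoin the new coordinates as variables. Each
squarefree $T_i$ is then a linear combination of the new variables and the
exceptional monomials. By general position, it involves at least one new
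variable. After eliminating those $T_i$ that consist of a single variable, we
have a presentation as in Theorem~\ref{main}, and so \eqref{MC} holds.

Our argument does not extend to monomials $M_i$ with repeated variables. Their
values in a lopsided box can be so sparse that the moment bound \eqref{holder}
has no analogue.

\begin{thebibliography}{BBDG}

\bibitem[AS]{AS} D. Altman, M. Sawhney, \emph{On polynomial progressions via
transference}, arXiv:2506.13010.

\bibitem[ADHL]{ADHL} I. Arzhantsev, U. Derenthal, J. Hausen, A. Laface,
\emph{Cox rings}, Cambridge University Press, 2015.

\bibitem[BT]{BT} V. Batyrev, Yu. Tschinkel, \emph{Manin's conjecture for toric
varieties}, J. Algebraic Geom. 7 (1998), 15--53.

\bibitem[BL]{BL} V. Bergelson, A. Leibman, \emph{Polynomial extensions of van
der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. 9 (1996),
725--753.

\bibitem[Bir]{Bir} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc.
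London Ser. A 265 (1962), 245--263.

\bibitem[BB]{BB} V. Blomer, J. Br\"udern, \emph{Counting in hyperbolic spikes:
the diophantine analysis of multihomogeneous diagonal equations}, J. Reine
Angew. Math. 737 (2018), 255--300.

\bibitem[BBDG]{BBDG} V. Blomer, J. Br\"udern, U. Derenthal, G. Gagliardi,
\emph{The Manin--Peyre conjecture for smooth spherical Fano varieties of
semisimple rank one}, arXiv:2004.09357.

\bibitem[BHB]{BHB} T. D. Browning, D. R. Heath-Brown, \emph{The geometric sieve
for quadrics}, Forum Math. 33 (2021), 147--165.

\bibitem[BM]{BM} T. D. Browning, L. Matthiesen, \emph{Norm forms for arbitrary
number fields as products of linear polynomials}, Ann. Sci. \'Ec. Norm.
Sup\'er. 50 (2017), 1383--1446.

\bibitem[CLT]{CLT} A. Chambert-Loir, Yu. Tschinkel, \emph{On the distribution
of points of bounded height on equivariant compactifications of vector groups},
Invent. Math. 148 (2002), 421--452.

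\bibitem[FMT]{FMT} J. Franke, Yu. Manin, Yu. Tschinkel, \emph{Rational points
of bounded height on Fano varieties}, Invent. Math. 95 (1989), 421--435.

\bibitem[GS]{GS} B. Green, M. Sawhney, \emph{Primes of the form $p^2+nq^2$},
arXiv:2410.04189.

\bibitem[GT1]{GT1} B. Green, T. Tao, \emph{Linear equations in primes}, Ann. of
Math. 171 (2010), 1753--1850.

\bibitem[GT2]{GT2} B. Green, T. Tao, \emph{The quantitative behaviour of
polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), 465--540.

\bibitem[GT3]{GT3} B. Green, T. Tao, \emph{The M\"obius function is strongly
orthogonal to nilsequences}, Ann. of Math. 175 (2012), 541--566.

\bibitem[HT]{HT} R. R. Hall, G. Tenenbaum, \emph{The average orders of Hooley's
$\Delta_r$-functions, II}, Compositio Math. 60 (1986), 163--186.

\bibitem[HHW]{HHW} J. Hausen, C. Hische, M. Wrobel, \emph{On torus actions of
higher complexity}, arXiv:1802.00417.

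\bibitem[HS]{HS} J. Hausen, H. S\"u\ss, \emph{The Cox ring of an algebraic
variety with torus action}, Adv. Math. 225 (2010), 977--1012.

\bibitem[Hen]{Hen} K. Henriot, \emph{Nair--Tenenbaum bounds uniform with
respect to the discriminant}, Math. Proc. Cambridge Philos. Soc. 152 (2012),
405--424; erratum, ibid. 157 (2014), 375--377.

\bibitem[Hom]{Hom} \emph{Manin's conjecture for equivariant compactifications
of algebraic groups and homogeneous spaces}, preprint, arXiv:2612.37749.

\bibitem[KKL]{KKL} N. Kravitz, B. Kuca, J. Leng, \emph{Quantitative
concatenation for polynomial box norms}, arXiv:2407.08636.

\bibitem[Le]{Leng} J. Leng, \emph{Efficient equidistribution of nilsequences},
arXiv:2312.10772.

\bibitem[LSS]{LSS} J. Leng, A. Sah, M. Sawhney, \emph{Quasipolynomial bounds on
the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17994.

\bibitem[Man]{Man} F. Manners, \emph{True complexity and iterated
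Cauchy--Schwarz}, arXiv:2109.05731.

\bibitem[MSTT]{MSTT} K. Matom\"aki, X. Shao, T. Tao, J. Ter\"av\"ainen,
\emph{Higher uniformity of arithmetic functions in short intervals I. All
intervals}, arXiv:2204.03754.

\bibitem[Mat]{Mat} L. Matthiesen, \emph{Correlations of the divisor function},
Proc. Lond. Math. Soc. 104 (2012), 827--858.

\bibitem[MTW]{MTW} L. Matthiesen, J. Ter\"av\"ainen, M. Wang,
\emph{Quantitative asymptotics for polynomial patterns in the primes},
arXiv:2405.12190.

\bibitem[Pel]{Pel} S. Peluse, \emph{Bounds for sets with no polynomial
progressions}, arXiv:1909.00309.

\bibitem[Pe1]{Pe1} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les
vari\'et\'es de Fano}, Duke Math. J. 79 (1995), 101--218.

\bibitem[Pe2]{Pe2} E. Peyre, \emph{Points de hauteur born\'ee, topologie
ad\'elique et mesures de Tamagawa}, J. Th\'eor. Nombres Bordeaux 15 (2003),
319--349.

\bibitem[PS]{PS} M. Pieropan, D. Schindler, \emph{Points of bounded height on
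certain subvarieties of toric varieties}, arXiv:2403.19397.

\bibitem[Sal]{Sal} P. Salberger, \emph{Tamagawa measures on universal torsors
and points of bounded height on Fano varieties}, Ast\'erisque 251 (1998),
91--258.

\bibitem[TZ1]{TZ1} T. Tao, T. Ziegler, \emph{The primes contain arbitrarily
long polynomial progressions}, Acta Math. 201 (2008), 213--305.

\bibitem[TZ2]{TZ2} T. Tao, T. Ziegler, \emph{Polynomial patterns in the
primes}, Forum Math. Pi 6 (2018), e1.

\end{thebibliography}

\end{document}
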